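\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,theorem}
\theoremstyle{change}
\newtheorem{lemma}{Lemma.}[section]
\newtheorem{prop}[lemma]{Proposition.}
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{cor}[lemma]{Corollary.}
\theorembodyfont{\normalfont}
\newtheorem{para}[lemma]{$\!\!$}
\newenvironment{blanko}[1]{\begin{para}{\bfseries #1}}{\end{para}}
\newenvironment{proof}{\par\noindent{\em Proof. }}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathscr G}\newcommand{\Am}{\mathscr A}\newcommand{\Sw}{\mathscr S}
\newcommand{\TT}{\mathscr T}\newcommand{\MM}{\mathscr M}\newcommand{\VV}{\mathscr V}
\newcommand{\PP}{\mathscr P}\newcommand{\Cp}{\mathsf C}\newcommand{\Ne}{\mathsf N}
\newcommand{\one}{\mathbf 1}\newcommand{\ga}[1]{\langle #1\rangle}
\newcommand{\Aut}{\operatorname{Aut}}

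\begin{document}

\begin{center}
{\LARGE Dyson--Schwinger equations and\\[4pt] resurgence in four dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\footnotesize
We prove that in four-dimensional $\phi^4$ theory the renormalised Green
functions of every finite truncation of the Dyson--Schwinger equations, and those
of the planar limit, are resurgent series. On every sheet, the singularities of
their Borel transforms are confined to the renormalon positions predicted by
't~Hooft and Parisi: the non-negative integer multiples of $2/\beta_0$ in the
massive case, and all integer multiples in the massless case. The massive series
are Borel summable in every direction of the left half-plane. The full momentum
dependence is kept throughout. The proof turns the combinatorial recursion for
graphs into a holomorphic fixpoint equation in a Banach space, whose linear part
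has discrete spectrum. The renormalon positions are read off from this spectrum.
\end{abstract}

{\footnotesize\tableofcontents}

\setcounter{section}{-1}
\section{Introduction}

The Dyson--Schwinger equations write each Green function of a quantum field
theory as a sum over primitive graphs with Green functions inserted. Their
combinatorics is well understood. Bergbauer and Kreimer~\cite{BK} solved them in
Hopf algebras of trees, and Kock~\cite{Kock} showed that they are fixpoint
equations $X\simeq 1+P(X)$ for polynomial functors over groupoids, with
truncations given by subfunctors. The motive for this line of work is to get
beyond perturbation theory. But the solution is a formal sum of graphs, and the
Feynman rules turn it into a power series that is expected to diverge even after
truncation. One is thus led to ask for the singularities of its Borel transform.

An answer was predicted in the late 1970s by 't~Hooft~\cite{tH77} and
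Parisi~\cite{Parisi}. If the beta function is $\beta_0g^2+\cdots$, there should be
singularities, the {\em renormalons}, at the points $2k/\beta_0$. In $\phi^4$
theory the integer $k$ is positive for ultraviolet renormalons, and negative for
the infrared ones of the massless theory. When there are only exponentially many
graphs of each order, nothing else should obstruct analytic continuation. In the
language of \'Ecalle~\cite{Ecalle}, the series should be {\em resurgent}. This is
the hypothesis on which the computation of non-perturbative terms from
perturbative ones rests.

The rigorous results known to us are of three kinds. First, the Borel transform of
massive $\phi^4_4$ converges near the origin (de Calan and Rivasseau~\cite{dCR},
see also~\cite{Kopper}), and indeed up to the first predicted renormalon (David,
Feldman and Rivasseau~\cite{DFR}). Second, the massive planar theory is Borel
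summable at negative coupling ('t~Hooft~\cite{tH83} and Rivasseau~\cite{Riv}, see
also~\cite{PS}); Rivasseau proposed the study of its renormalons as a further
programme. Third, resurgence has been analysed for equations whose Green functions
depend on a single scale~\cite{BC,BD,BDY,Clavier}. There are also physical
arguments from the renormalisation group equation, such as~\cite{BMV}.

\bigskip

The present paper proves that the predicted points are the only possible
singularities, for every finite truncation of $\phi^4_4$ (such as the parquet
approximation) and for the planar theory, which has infinitely many primitive
graphs. The results are Theorem~\ref{thm:massive} for the massive case and
Theorem~\ref{thm:massless} for the massless case. They concern the actual
renormalised Feynman integrals, with no kinematic approximation. They do not
assert that each of the allowed points is singular, and they do not cover the
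untruncated theory, which has factorially many graphs.

The idea is to use a different fixpoint equation. Kock~\cite{Kock} explains that
trees of graphs are the same thing as graphs with a nesting. If the nesting is
made to record scales, as in the tree expansion of Gallavotti and
Nicol\`o~\cite{GN}, then adding one layer is a step $\TT$ of the Wilson--Polchinski
renormalisation group~\cite{Pol}. The Green functions are then obtained from a
formal solution of
$$
Y(z)=\TT\big(Y(z-\tau+\rho/z)\big),
$$
where $z$ is an inverse coupling and $\tau$ is the size of the step. (Formal
expansions of this kind were studied by Wieczerkowski~\cite{Wie}.) We construct a
Banach space on which $\TT$ is holomorphic and the non-zero spectrum of its linear
part $L$ lies in $\{e^{-k\tau}\}$. In the Borel plane the equation is solved by
convolutions and by the resolvent $(1-e^{\tau\zeta}L)^{-1}$, which is singular
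only at points $k+2\pi i n/\tau$. The Green functions do not depend on $\tau$, so
only the real points remain.

The analysis in the Borel plane builds on Sauzin's deformation of convolution
paths~\cite{Sau13,Sau15}. For difference equations in finitely many unknowns,
resurgence was proved by Kamimoto~\cite{Kam}. We need infinitely many unknowns and
the eigenvalue $1$, and give a direct proof.

\bigskip

Section~\ref{sec:green} defines the series and states the theorems, and
Section~\ref{sec:ex} checks their hypotheses for truncations and for planar
graphs. Section~\ref{sec:res} treats fixpoint equations in Banach spaces.
Sections~\ref{sec:rg} and~\ref{sec:fix} set up and solve the equation above, and
Sections~\ref{sec:massive} and~\ref{sec:massless} complete the proofs.

\section{Green functions}\label{sec:green}

\begin{blanko}{Graphs.}
Graphs are finite and connected, with vertices of valence $2$ or $4$, and they
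have legs unless otherwise stated. We write $v(G)$, $e(G)$, $n(G)$ for the numbers
of vertices, inner edges and legs. A graph is {\em divergent} if $n(G)$ is $2$ or
$4$, and {\em convergent} if $n(G)\ge6$. A {\em corolla} has one vertex and no
inner edges. A {\em subgraph} is a connected set of vertices and inner edges; all
other half-edges at its vertices are its legs. A set $H$ of inner edges of $G$
partitions the vertices into subgraphs, whose set is denoted $\pi_0H$.

For a finite set $S$, the symbol $\int^G$ denotes the homotopy sum over the
groupoid of graphs with leg set $S$. This is the sum over isomorphism classes with
factors $1/|\Aut G|$, where isomorphisms fix the legs.
\end{blanko}

\begin{blanko}{Weight systems.}
A {\em weight system} assigns to each non-empty set $S$ of even cardinality a
finite-dimensional normed space $E(S)$, isometrically functorial in bijections,
with $E(2)=\C$ the trivial representation. For a graph $G$ put
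$E^G=\bigotimes_vE(v)$ with the projective norm, a vertex standing for its set of
half-edges. The system further assigns to each $G$ with leg set $S$ a linear map
$w_G:E^G\to E(S)$. These maps are natural in isomorphisms, are the identity on
corollas, are unchanged when a bivalent vertex is erased, and satisfy
\begin{equation}\label{eq:subst}
w_G=w_{G/\gamma}\circ(w_\gamma\otimes\mathrm{id})
\qquad\text{for every divergent subgraph }\gamma .
\end{equation}
The system is {\em tame} if there is $\varepsilon_0>0$ with
$\int^G\varepsilon_0^{v(G)}\|w_G\|<\infty$ for every $S$. Its space of
{\em couplings} is $\Cp=E(4)^{\mathfrak S_4}$.
\end{blanko}

\begin{blanko}{Renormalised Feynman rules.}\label{BPHZ}
Put
$$
C^\mu_{[s,t]}(k)=\int_s^te^{-\alpha(k^2+\mu)}\,d\alpha .
$$
Give the inner edges of a four-valent graph $G$ the propagator
$C^{m^2}_{[\varepsilon,\infty]}$, and integrate each loop with $d^4k/(2\pi)^4$.
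Bogoliubov's $R$-operation subtracts from each 1PI divergent subgraph $\gamma$ its
Taylor polynomial of degree $4-n(\gamma)$ at zero momentum. The result has the
form
$$
\int_{\alpha_e\ge\varepsilon}J_G(\alpha,p)\,e^{-m^2\sum\alpha_e}\,d\alpha ,
$$
with $J_G$ independent of $m$ and $\varepsilon$. We use the BPHZ theorem in the
following form~\cite{Hepp,BZ,dCR}: {\em for all $m>0$ and real external momenta
$p$, this integral converges absolutely for $\varepsilon=0$.} Call its value
$I_G(p)$. The {\em Green functions} are the formal series in $\lambda\in\Cp$
$$
\GG_S(p;\lambda)=\int^Gw_G(\lambda^{\otimes v(G)})\,I_G(p),
$$
summed over four-valent graphs. They are homogeneous of degree $4-|S|$ in $(p,m)$.
\end{blanko}

\begin{blanko}{Counterterms.}\label{counter}
Put $\Delta=p^2+m^2$. Let $\GG^\varepsilon_S(\nu)$ be the subtracted series with
cutoff $\varepsilon$, four-valent vertex $\nu_4\in\Cp$ and bivalent vertex
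$\nu_0+\nu_2\Delta$. It is a formal series in $\nu=(\nu_0,\nu_2,\nu_4)$. We recall
three standard facts.

(a) By Bogoliubov's formula and \eqref{eq:subst}, $\GG^\varepsilon_S(\nu)$ is the
unsubtracted series whose {\em bare} parameters are $\nu$ plus the counterterms.
This formal change of parameters has unipotent linear part, so it is invertible.

(b) The subtractions make $\nu$ the local part of the 1PI functions. That is, with
$C=e^{-\varepsilon\Delta}/\Delta$,
\begin{equation}\label{eq:norm}
\frac{\GG^\varepsilon_2}{1+C\GG^\varepsilon_2}=\nu_0+\nu_2\Delta+O(|p|^4),\qquad
\frac{\GG^\varepsilon_4}{(1+C\GG^\varepsilon_2)^4}\Big|_{p=0}=\nu_4 .
\end{equation}

(c) An edge carrying $j$ vertices $1$ and $k$ vertices $\Delta$ contributes
$$
\frac1{j!}\int e^{-\alpha\Delta}\big(\alpha-(j+k+1)\varepsilon\big)_+^j\,d\alpha .
$$
By \ref{BPHZ} with a smaller mass and dominated convergence,
$\GG^\varepsilon_S(\nu)$ has a coefficientwise limit $\GG^0_S(\nu)$. When
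$\nu_0=0$, the bivalent vertices just multiply each edge and leg by
$Z=(1-\nu_2)^{-1}$. Hence, with $n=|S|$,
\begin{equation}\label{eq:Z}
\GG^0_S(0,\nu_2,\nu_4)+\delta_{n,2}\Delta
=Z^{n/2}\big(\GG_S(p;Z^2\nu_4)+\delta_{n,2}\Delta\big).
\end{equation}
\end{blanko}

\begin{blanko}{Tame theories.}\label{theory}
The {\em one-loop beta function} is the quadratic map $b:\Cp\to\Cp$,
$$
b(\lambda)=\frac1{32\pi^2}\sum_Gw_G(\lambda\otimes\lambda),
$$
summed over the three labelled one-loop bubbles. A {\em tame theory} is a tame
weight system together with $\lambda_*\in\Cp$ and a linear form $\ell$ on $E(4)$,
subject to two conditions.

(1) We have $b(\lambda_*)=\lambda_*$ and $\ell(\lambda_*)=1$, and $Db(\lambda_*)$
has no eigenvalue in $\{2,3,\dots\}$ on $\Cp/\C\lambda_*$.

(2) The form $\ell$ and the identity of $E(2)$ are observable. Here a linear form
$\chi$ on $E(S)$ is {\em observable} if $\chi\GG_S(p;\lambda)$ depends on $\lambda$
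only through
$$
a=-\ell(\lambda).
$$
In the examples $a=\beta_0g/2$, where $g$ is the usual coupling constant.
\end{blanko}

\begin{blanko}{Resurgence.}
The Borel transform of a series $f=\sum_{n\ge0}f_nz^{-n}$ with coefficients in a
Banach space is $\hat f=\sum_{n\ge1}f_n\zeta^{n-1}/(n-1)!$. Let $\Omega\subset\C$
be closed, discrete and stable under addition, with $0\in\Omega$. Then $f$ is
{\em $\Omega$-resurgent} if $\hat f$ converges near $0$ and continues analytically
along every path in $\C\setminus\Omega$ that starts near $0$. We call $f$
{\em summable} if moreover $\Omega\subset\{\operatorname{Re}\zeta\ge0\}$ and
$\hat f$ grows at most exponentially on every closed subsector of the open left
half-plane. Series in $a$ are read as series in $z=1/a$. We write
$\N=\{0,1,2,\dots\}$.
\end{blanko}

\begin{theorem}\label{thm:massive}
In a tame theory, for every observable $\chi$, every $m>0$ and all real momenta
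$p$, the series $\chi\GG_S(p)\in\C[[a]]$ is $\N$-resurgent and summable.
\end{theorem}

\begin{blanko}{The massless limit.}
To let $m$ tend to $0$ one must normalise at a fixed length scale. We smear the
fields with the heat kernel. For $f$ a polynomial in $p$ times a plane wave
$e^{i\sum p_sx_s}$, put
$$
\Sw_S(f)=\int_{\sum p_s=0}f(p)\big(\GG_S(p)+\delta_{n,2}\Delta\big)
\prod_{s\in S}C^{m^2}_{[1,\infty]}(p_s)\,dp .
$$
Let $\varrho=1+O(a)$ be $\Sw_2(1)$ divided by its constant term, and let
$\tilde a=a+O(a^2)$ be $\varrho^{-2}\ell\Sw_4(1)$ divided by its leading
coefficient.
\end{blanko}

\begin{theorem}\label{thm:massless}
In a tame theory, for every observable $\chi$, the expansion of
$\varrho^{-n/2}\chi\Sw_S(f)$ in powers of $\tilde a$ converges coefficientwise as
$m\to0$. The limit is $\Z$-resurgent.
\end{theorem}

\section{Truncations and planar graphs}\label{sec:ex}

Both families of examples need an auxiliary coupling, which only renormalises the
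mass. Call $v$ a {\em tadpole vertex} if removing the point $v$ from the graph
detaches a part without legs.

\begin{lemma}\label{lem:obs}
Consider a family of linear forms $\chi$ that includes $\ell$ and the identity of
$E(2)$. Suppose $\chi w_G(\bigotimes_v\lambda_v)=0$ whenever
$\lambda_v\in\Cp\cap\ker\ell$ at some vertex $v$ that is not a tadpole vertex. Then
all these forms are observable.
\end{lemma}

\begin{proof}
A tadpole vertex and its detached part form a two-leg subgraph whose amplitude
does not depend on the momentum. Split the bare coupling along
$\Cp=\C\lambda_*\oplus(\Cp\cap\ker\ell)$. By \eqref{eq:subst}, the second component
affects the series $\chi\GG^\varepsilon_S$ only through a shift of the bare mass.
So these series depend on three bare parameters. By \eqref{eq:norm}, those are
determined by $\nu_0$, $\nu_2$ and $\ell(\nu_4)$. Now let $\varepsilon\to0$.
\end{proof}

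\begin{blanko}{Primes.}
A {\em vacuum graph} is a graph without legs, with bivalent vertices erased; the
circle is allowed. A {\em $k$-cut} is a partition of its vertices into non-empty
sides $A$ and $A^c$ joined by $k$ edges. Note that $k$ is even. We write $H/A$ for
the result of shrinking $A$, with all edges inside it, to a point. A {\em prime} is
a vacuum graph with at least three vertices that has no $2$-cut, and no $4$-cut
with at least two vertices on each side.

The {\em completion} of a four-leg graph joins the legs to a new vertex, and that
of a two-leg graph joins them to each other. Primes are the completions of the
primitive four-leg graphs~\cite{Schnetz}. The smallest is the doubled triangle,
which completes the bubble.

A {\em truncation} is a set $\PP$ of primes containing the doubled triangle.
(Primitive graphs with the same completion are kept or dropped together, because
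they occur as overlapping subdivergences of self-energy graphs.)
\end{blanko}

\begin{lemma}\label{lem:f}
For each truncation $\PP$ there is a $\{0,1\}$-valued function $f$ on vacuum graphs
which is $1$ on graphs with at most two vertices, is the indicator of $\PP$ on
primes, and satisfies $f(H)=f(H/A)f(H/A^c)$ for every $2$-cut and for every $4$-cut
with connected sides.
\end{lemma}

\begin{proof}
Factor $H$ by repeatedly splitting it into $H/A$ and $H/A^c$. Use a $2$-cut if
there is one, and otherwise a $4$-cut with at least two vertices on each side. We
show by induction on the number of vertices that the resulting primes do not
depend on the choices. Two possible first cuts have the same size $k$, which is
minimal. If they do not cross, the two splittings commute. If they cross, counting
edges shows that the four corners are $k$-cuts forming a ring, with $k/2$ edges
between neighbours. Either choice then leads to the factors of the four graphs
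$H/X^c$, with $X$ a corner, and to two doubled triangles if $k=4$.

Let $f(H)=1$ if and only if all these primes lie in $\PP$. It remains to treat a
$4$-cut $A$ with connected sides when $H$ has a $2$-cut $X$. If the cuts cross,
then $A\cap X$ and $A\setminus X$ are joined by exactly one edge, so by parity one
of them is a $2$-cut. We may therefore assume $X\subset A$. Split off $X$ from both
$H$ and $H/A^c$, and apply induction to $H/X$.
\end{proof}

The Green functions of the truncation, with two or four legs, are
\begin{equation}\label{eq:trunc}
\int^Gf(\text{completion of }G)\,(-g)^{v(G)}I_G(p).
\end{equation}
These are the sums over the graphs generated by the retained primitives. When
$\PP$ has only one element this is the parquet approximation.

\begin{prop}\label{prop:trunc}
Suppose $\PP$ is finite, or has at most exponentially many members of each size.
Then the series \eqref{eq:trunc} are observable Green functions of a tame theory,
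with $a=3g/32\pi^2$.
\end{prop}

\begin{proof}
We record how a graph behaves in all contexts, as in~\cite{FLS}. For a two-leg
graph $\gamma$ let $[\gamma]$ be $f$ of its completion. For a four-leg graph let
$[\gamma]\in\C^4$ have as zeroth coordinate $f$ of the completion, and as other
coordinates $f$ of the three graphs obtained by joining the legs in pairs. Let
$E(4)$ be the span of these vectors, and put $E(S)=0$ for $|S|\ge6$.

Insert $\gamma$ at a four-valent vertex $v$ of a vacuum graph $H$. If removing the
point $v$ leaves $H$ connected, Lemma~\ref{lem:f} shows that $f(H)$ gets multiplied
by the zeroth coordinate of $[\gamma]$. Otherwise the two parts pair up the
half-edges at $v$, and the rule for $2$-cuts shows that $f(H)$ gets multiplied by
the coordinate of that pairing. In each case the result is linear in $[\gamma]$. So
$$
w_G\big(\textstyle\bigotimes_v[\gamma_v]\big)=[G\text{ with each }\gamma_v\text{ inserted at }v]
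$$
defines linear maps, and these satisfy \eqref{eq:subst} by construction.

For tameness we count the vacuum graphs with $f=1$, by two Dyson--Schwinger
equations. Those without $2$-cut, opened at a vertex, arise by repeated insertion
of the retained primitives. Their generating series is thus majorised by the
solution of $Y=t+\sum_{k\ge2}p_kY^k$, where $p_k$ grows at most exponentially. This
solution converges, by the implicit function theorem. The general ones, opened at
an edge, arise from the former by repeated insertion into edges. Their series is
majorised by the solution of $X=1+\sum_{k\ge1}c_kt^kX^{2k}$, where $c_k$ grows at
most exponentially, and this converges too.

Now fix a basis $[\gamma_i]$ of $E(4)$. If $w_G\ne0$, then inserting suitable
$\gamma_i$ into $G$ and closing the legs gives a graph with $f=1$ and $O(v(G))$
vertices. One recovers $G$ from it by reopening, contracting some edges and adding
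bivalent vertices. So there are exponentially many such $G$. The norm $\|w_G\|$ is
at most exponential, since its values on basis tensors have coordinates $0$ or $1$.

A coupling has the form $(x;y,y,y)$, and the corolla has $x=y=1$. The bubble in the
first channel gives $(x^2;y^2,x^2,x^2)$, so
$$
32\pi^2\,b(x,y)=(3x^2,\ y^2+2x^2).
$$
Take $\lambda_*=\frac{32\pi^2}3(1,1)$ and $\ell=3x/32\pi^2$. The only possible
eigenvalue on $\Cp/\C\lambda_*$ is $2/3$. Lemma~\ref{lem:obs} applies, because a
vertex that is not a tadpole vertex does not disconnect the completion.
\end{proof}

\begin{prop}\label{prop:planar}
The planar single-trace Green functions, with any number of legs, of the matrix
field with action
$N\int\operatorname{tr}\big(\frac12(\partial\phi)^2+\frac12m^2\phi^2+\frac g4\phi^4\big)$
are observable Green functions of a tame theory, with $a=g/8\pi^2$.
\end{prop}

\begin{proof}
Let $E(S)$ have as basis the permutations of $S$ with all cycles even, and give it
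the $\ell^1$ norm. View a permutation as an oriented sphere with one marked
boundary circle for each cycle. Given a permutation at each vertex of $G$, join
the spheres by bands along the inner edges, and cap the unmarked circles. If the
result has genus $0$ and only even circles, let $w_G$ return the corresponding
permutation. Otherwise let it return $0$.

For \eqref{eq:subst} we must see that $G$ gives $0$ if a subgraph $\gamma$ does.
This is clear if $\gamma$ gives positive genus. If $\gamma$ gives an odd circle and
$G$ has genus $0$, then a curve parallel to that circle separates the surface. As
all valences are even, each side has an odd number of legs, so $G$ has an odd
circle.

We have $\|w_G\|\le1$, and $w_G=0$ unless $G$ is planar. Tameness follows from the
exponential bound on the number of planar maps~\cite{Tutte}.

A coupling is $x$ times the sum of the six $4$-cycles plus $y$ times the sum of the
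three pairings. Consider the bubble with legs $1,2$ at one vertex. The terms in
$x^2$ give four $4$-cycles twice each, the pairing $(12)(34)$ eight times, and the
other pairings twice each. The remaining terms give $(8xy+y^2)(12)(34)$. Summing
over channels,
$$
32\pi^2\,b(x,y)=(4x^2,\ y^2+8xy+12x^2).
$$
Take $\lambda_*=8\pi^2(1,-2+2i\sqrt2)$, and let $\ell$ be the coefficient of a
$4$-cycle divided by $8\pi^2$. The eigenvalue on $\Cp/\C\lambda_*$ is $1+i\sqrt2$.

In genus $0$, the neck of a vertex carrying a pairing separates the surface. If
all legs lie on one circle, this vertex is therefore a tadpole vertex. By
Lemma~\ref{lem:obs}, the coefficients of cyclic permutations are observable. For
$(x,y)=(-g,0)$ they are the planar single-trace functions.
\end{proof}

\begin{cor}
The Borel transforms in $g$ of the massive Green functions continue along every
path avoiding $\frac{32\pi^2}3\N$ for a finite truncation, and along every path
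avoiding $8\pi^2\N$ for the planar theory.
\end{cor}

\section{Resurgent solutions of fixpoint equations}\label{sec:res}

In this section series have coefficients in Banach spaces and no constant term.
Formal series are substituted into holomorphic maps by Taylor expansion.

\begin{blanko}{Gauges.}
Let $\eta$ be the distance to $\Omega$, and choose $r_0>0$ such that
$\eta(\zeta)=|\zeta|$ for $|\zeta|\le r_0$. The {\em length} of a Lipschitz path
$\gamma$ in $\C\setminus\Omega$ will mean $\int|d\gamma|/\eta(\gamma)$. We measure
an $\Omega$-resurgent series $f$ by a function $\ga f(r)$ of one of two kinds.

For a {\em path gauge}, fix $\kappa>1$. For $0<r\le r_0$, let $\ga f(r)$ be the
supremum of $\|\hat f\|$ at the ends of the paths of length at most $\log\kappa$
that start on the circle $|\zeta|=r$. On such paths $|\zeta|\le\kappa r$ and
$\eta\ge r/\kappa$. The function $\ga f$ is bounded: the paths with
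$r\le r_0/\kappa$ stay in the disc of radius $r_0$, and those with
$r\ge r_0/\kappa$ form a compact family.

For a {\em sector gauge}, used for summable series only, fix a closed subsector of
the left half-plane and put $\kappa=1$. For $r>0$, let $\ga f(r)$ be the supremum of
$\|\hat f\|$ on the points of modulus $r$ in the sector.

In both cases $f=O(z^{-N-1})$ implies $\ga f\le Ar^Ne^{Ar}$ for some $A$. A sequence
that is uniformly Cauchy for a path gauge has a limit whose Borel transform
continues along all paths of length less than $\log\kappa$.
\end{blanko}

\begin{lemma}\label{lem:conv}
If $f$ and $g$ are $\Omega$-resurgent, so is $f\otimes g$. If $\ga f\le F$ and
$\ga g\le G$ with $F,G$ continuous, then
$$
\ga{f\otimes g}(r)\le\kappa\,(F*G)(r)=\kappa\int_0^rF(s)G(r-s)\,ds .
$$
\end{lemma}

\begin{proof}
The Borel transform of the product is $\hat f*\hat g$, so the sector case is
immediate. For a path $\gamma$ of length at most $\log\kappa$ with $|\gamma(0)|=r$,
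we use the flow of Sauzin~\cite{Sau13}:
$$
\dot\xi_s=\frac{\eta(\xi_s)}{\eta(\xi_s)+\eta(\gamma-\xi_s)}\,\dot\gamma,\qquad
\xi_s(0)=s\gamma(0),\qquad0\le s\le1 .
$$
The denominator is at least $\eta(\gamma)$, since $\Omega+\Omega\subset\Omega$. So
the right-hand side is Lipschitz in $\xi_s$ with constant
$|\dot\gamma|/\eta(\gamma)$, and Gronwall's lemma gives
$|\partial_s\xi_s|\le\kappa r$. We have $\xi_0=0$ and $\xi_1=\gamma$. Moreover
$|\dot\xi_s|\le\eta(\xi_s)|\dot\gamma|/\eta(\gamma)$, and likewise for
$\gamma-\xi_s$. Hence for $0<s<1$ both of these paths avoid $\Omega$ and have length
at most $\log\kappa$.

Continue $\hat f$ along $\xi_s$ and $\hat g$ along $\gamma-\xi_s$. The resulting
germs vary continuously with $(s,t)$, so their radii are bounded below. For $\zeta$
near $\gamma(t)$, integrate $\hat f(\xi)\otimes\hat g(\zeta-\xi)\,d\xi$ along
$s\mapsto\xi_s(t)$ and then along the segment to $\zeta$. By Cauchy's theorem this
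holomorphic function of $\zeta$ is locally independent of $t$, so it continues
$\hat f*\hat g$. Its value at the end of $\gamma$ is at most
$\int_0^1F(sr)G((1-s)r)\,\kappa r\,ds$.
\end{proof}

In particular, if $\ga f\le Ae^{Ar}$ then
\begin{equation}\label{eq:power}
\ga{f^{\otimes k}}\le(\kappa A)^k\,r^{k-1}e^{Ar}/(k-1)! .
\end{equation}
For scalar series the next lemma is essentially in~\cite{Sau15}.

\begin{lemma}\label{lem:closed}
Let $f$ be $\Omega$-resurgent. Then so is $\Psi(f)$ for every map $\Psi$ holomorphic
near $0$. So is the re-expansion of $f$ in powers of any scalar $\Omega$-resurgent
series $a=z^{-1}+O(z^{-2})$. The same statements hold for summable series.
\end{lemma}

\begin{proof}
For the first claim, sum the Taylor series of $\Psi$ using \eqref{eq:power} and
Cauchy's estimates. This gives $\ga{\Psi(f)-\Psi(0)}\le A'e^{A'r}\sup\|\Psi\|$, with
the supremum over a fixed ball and $A'$ independent of $\Psi$.

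Multiplication by $z$ differentiates the Borel transform, so the first claim gives
$1/a=z+c+\varphi(z)$ with $\varphi$ resurgent (or summable). A translation of the
variable multiplies Borel transforms by an exponential, so we may take $c=0$.
Lagrange's formula for the re-expansion is
$$
f+\sum_{k\ge1}\frac{(-1)^k}{k!}\,\partial_z^{k-1}(\varphi^k\partial_zf).
$$
Since $\partial_z$ becomes multiplication by $-\zeta$, the $k$th term has gauge at
most $A'^kr^{2k}e^{A'r}/k!^2$. The sum of these grows at most exponentially.
\end{proof}

\begin{theorem}\label{thm:fix}
Let $\sigma(z)=z-t+h(z)$, with $t\ne0$ real and $h$ a convergent series in $1/z$
without constant term. Let $\Phi$ be a holomorphic map from a neighbourhood of $0$
in $B'\times B$ to $B$, with $\Phi(0)=0$, and let $L$ be its derivative at $0$ in
the second variable. Assume that $(1-e^{t\zeta}L)^{-1}$ exists for
$\zeta\notin\Omega$ and has at most a simple pole at $0$. If $U$ is
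$\Omega$-resurgent and the formal series $Y$ satisfies
$$
Y=\Phi(U,Y\circ\sigma),
$$
then $Y$ is $\Omega$-resurgent. If $t>0$ and $U$ is summable, then $Y$ is summable.
\end{theorem}

\begin{proof}
Fix a path gauge, and for the last claim also a sector gauge. The estimates below
hold for both. We use two large parameters $N$ and $c$. Constants $A$ depend on
neither, and constants $A'$ may depend on $N$.

Write $Y=Y_N+W$, where $Y_N$ consists of the terms up to $z^{-N-2}$. Put
$V=Y_N\circ\sigma$ and expand
$$
\Phi(U,V+X)=\Phi(U,V)+LX+\sum_{k\ge1}\Phi_kX^{\otimes k}.
$$
Let $\mathsf R$ multiply Borel transforms by $(1-e^{t\zeta}L)^{-1}$. The equation
becomes
\begin{equation}\label{eq:W}
W=\mathsf R\big(d+\mathscr N(W)\big),
\end{equation}
where $d=\Phi(U,V)-Y_N=O(z^{-N-3})$ and
$$
\mathscr N(W)=L\big(W\circ\sigma-W(z-t)\big)+\sum_{k\ge1}\Phi_k\,(W\circ\sigma)^{\otimes k}.
$$

We bound the ingredients. With $v(r)=r/(1+r)$, the hypothesis on $L$ gives
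$\ga{\mathsf Rf}\le A\ga f/v$. The series $\Phi_1$ has no constant term, and its
coefficient of $1/z$ does not depend on $N$. Hence
$\ga{\Phi_1}\le(A+A'r)e^{A'r}$. By the proof of Lemma~\ref{lem:closed}, each
$\Phi_k$ is a constant of norm at most $A'^k$ plus a series of gauge at most
$A'^ke^{A'r}$. Finally,
$W\circ\sigma=\sum_kh^k(\partial_z^kW)(z-t)/k!$, and
$|\zeta^ke^{t\zeta}|/k!\le A^{k+1}$ at all points seen by the gauges. So if
$\ga W\le F$, then by \eqref{eq:power}
$$
\ga{W(z-t)}\le AF,\qquad\ga{W\circ\sigma-W(z-t)}\le Ae^{Ar}*F .
$$

Now put $\omega(r)=v(r)^N(1+r)^{-2}e^{cr}$ and $\|W\|=\sup\ga W/\omega$. We claim
that
\begin{equation}\label{eq:omega}
\omega*\omega\le8\,v\omega,\qquad
\big((A+A'r)e^{A'r}\big)*\omega\le\Big(\frac{4A}{N+1}+o(1)\Big)v\omega ,
\end{equation}
where $o(1)$ refers to $c\to\infty$. The first inequality holds because $v$ is
increasing and the convolution square of $(1+r)^{-2}$ is at most $8(1+r)^{-2}$. In
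the second, for $r\le1$ and $c\ge A'$, the term with coefficient $A$ is at most
$Ae^{cr}\int_0^rv^Nv'\le4Av\omega/(N+1)$. For the rest, use
$\omega(r-s)\le(1+s)^2e^{-cs}\omega(r)$, together with $s\le2v(r)$ if $r\le1$ and
$1\le2v(r)$ if $r\ge1$.

By these bounds and Lemma~\ref{lem:conv}, the right-hand side of \eqref{eq:W} is
Lipschitz on a small ball $\|W\|\le\epsilon$, with constant at most
$A/N+A'\epsilon+o(1)$. Also $\ga{\mathsf Rd}\le A'r^{N+1}e^{A'r}$, so
$\|\mathsf Rd\|=o(1)$. Choose $N$, then $\epsilon$, then $c$, so that it is a
contraction of the ball. The iterates starting from $0$ are resurgent (or
summable) and form a Cauchy sequence. Their limit is a formal solution of
\eqref{eq:W} of order $O(z^{-N-1})$. Its Borel transform continues along all paths
of length less than $\log\kappa$, and is bounded by $\epsilon\omega$.

This limit is $W$. Indeed, suppose two such solutions differ first by $yz^{-n}$,
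with $n>N$. Then their images under $\mathscr N$ differ by $O(z^{-n-1})$, with
leading coefficient at most $A\|y\|$. Applying $\mathsf R$ gives
$\|y\|\le A\|y\|/n$, so $y=0$ when $N$ is large. As the gauges were arbitrary, the
theorem follows.
\end{proof}

\section{The renormalisation map}\label{sec:rg}

Fix a tame theory and $\tau>0$. Put
$$
q=e^{-\tau},\qquad M=e^{\tau/2},\qquad\delta=M^{-1/2},\qquad
\Gamma_\mu=C^\mu_{[1,1/q]}\quad(\mu\in\C,\ |\mu|<1).
$$

\begin{blanko}{Kernels and propagators.}
Let $\mathscr O(S)$ be the Banach space of $O(4)$-invariant holomorphic functions
on the tube
$$
\Big\{p\in(\C^4)^S:\ \sum p_s=0,\ \sum|\operatorname{Im}p_s|<1\Big\},
$$
with finite norm $\sup|f(p)|e^{-|p|}$, where $|p|=\sum|p_s|$. The same norm is used
for vector-valued functions.

Put $K=1+e^{1/q}\int k^{-2}e^{-k^2+2|k|}\,d^4k$. A {\em propagator} is an invariant
holomorphic function $C$ on $|\operatorname{Im}k|<1$ such that
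$$
\int_{\mathbb R^4}|C(k)|e^{2|k|}\,d^4k\le K,\qquad T:=1+\sup|C(k)|e^{2|k|}<\infty .
$$
Examples are $\Gamma_\mu$, and $C^\mu_{[s,t]}$ for $\mu\ge0$ and
$1\le s\le t<\infty$. We also allow $t=\infty$ when $\mu>0$. In that case the
propagator and the resulting amplitudes are taken on a narrower tube.
\end{blanko}

\begin{lemma}\label{lem:amp}
Join $c$ kernels $f_i$ by $l$ propagators into a connected diagram. Its amplitude
is holomorphic on the tube and has norm at most $K^lT^{c-1}\prod\|f_i\|$. For
$c=1$ no narrowing of the tube is needed.
\end{lemma}

\begin{proof}
Choose a spanning tree, and let the momenta of the other edges be real integration
variables. The imaginary parts of the momenta at any one kernel are then sums of
the $\operatorname{Im}p_s$ over disjoint sets of legs. So each kernel is evaluated
within its tube. The bounds on the kernels produce $e^{|p|}$, and a factor
$e^{2|k|}$ for each edge. Each tree edge therefore costs at most $T$, and each
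other edge at most $K$.
\end{proof}

\begin{blanko}{Counting nestings.}
Put $\Ne(G)=1$ for corollas and $\Ne(G)=0$ for other divergent graphs. For
convergent $G$ define, by induction on $e(G)$,
\begin{equation}\label{eq:N}
\Ne(G)=\delta^{n(G)}\sum_H\ \prod_{\gamma\in\pi_0H}\Ne(\gamma),
\end{equation}
where $H$ runs over the proper subsets of the set of inner edges. The following
estimate is a form of the argument of~\cite{FMRS}.
\end{blanko}

\begin{lemma}\label{lem:nest}
We have $\Ne(G)\le(1-\delta)^{-4v(G)}$.
\end{lemma}

\begin{proof}
Unfolding \eqref{eq:N} bounds $\Ne(G)$ by the sum over nestings of
$\prod_\gamma\delta^{n(\gamma)}$. Here a nesting is a set of subgraphs other than
corollas, any two of them nested or vertex-disjoint. Let $d(x)$ be the number of
members containing a vertex or inner edge $x$, and put $d=0$ on the legs of $G$.
The function $d$ determines the nesting, whose members are the components of the
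sets $\{d\ge k\}$.

A half-edge at $v$ belonging to the edge or leg $e$ is a leg of exactly
$d(v)-d(e)\ge0$ members. These differences determine $d$, since $G$ is connected
and has a leg, and their sum is $\sum_\gamma n(\gamma)$. Now sum a geometric series
for each half-edge.
\end{proof}

\begin{blanko}{Interactions.}
Put $\varepsilon_1=\varepsilon_0(1-\delta)^4/4K^2$. An {\em interaction} is a family
$x=(x_G)$ with $x_G\in\mathscr O(\text{legs of }G)\otimes E^G$, natural in
isomorphisms, such that
$$
\|x_G\|\le\|x\|\,\varepsilon_1^{v(G)}K^{e(G)}\Ne(G)
$$
for a finite least constant $\|x\|$. Interactions form a Banach space $B$. The only
divergent graphs with non-zero entries are the corollas, whose entries we write
$x_2$ and $x_4$.

For a propagator $C$ define
$$
A_G(x;C)=\sum_H\int\bigotimes_{\gamma\in\pi_0H}x_\gamma\prod_{e\notin H}C(k_e),\qquad
\Am_S(x;C)=\int^Gw_GA_G(x;C).
$$
Here $H$ runs over all sets of inner edges, and the first integral is over the
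loop momenta left after contracting $H$. Define a new interaction $R_Cx$ by
$$
(R_Cx)_G=A_G(x;C)\quad(G\text{ convergent}),\qquad
(R_Cx)_n=\Am_n(x;C)\quad(n=2,4).
$$
Thus convergent graphs are remembered, and divergent graphs are summed into
vertices.

For $\|x\|\le1/T$, Lemma~\ref{lem:amp} gives
$$
\|A_G(x;C)\|\le\|x\|\,\varepsilon_1^{v(G)}K^{e(G)}\sum_H\prod_{\gamma\in\pi_0H}\Ne(\gamma).
$$
By Lemma~\ref{lem:nest} and $e(G)\le2v(G)$, this is at most
$\varepsilon_0^{v(G)}\|x\|$. By tameness, $\Am_S$ is holomorphic near $x=0$, and
its linear part is bounded independently of $T$. For convergent $G$,
\eqref{eq:N} gives instead
\begin{equation}\label{eq:AG}
\|A_G(x;C)\|\le2\delta^{-n(G)}\|x\|\,\varepsilon_1^{v(G)}K^{e(G)}\Ne(G).
\end{equation}
The factor $\delta^{-n(G)}$ may take the family $R_Cx$ out of $B$, but rescaling
brings it back.
\end{blanko}

\begin{blanko}{The renormalisation map.}
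Put
$$
F_\mu(x)_G(p)=M^{4-n(G)}(R_{\Gamma_\mu}x)_G(p/M).
$$
By \eqref{eq:AG}, the entries with $n\ge6$ legs contribute at most
$2M^{4-n/2}\|x\|$ to the norm. So $F_\mu(x)$ is bounded and entrywise holomorphic
near $(\mu,x)=0$. It is therefore a holomorphic map to $B$, and $F_\mu(0)=0$.
\end{blanko}

\begin{lemma}\label{lem:semi}
For $0\le\mu<1$, $1\le\Lambda\le\infty$ (finite if $\mu=0$), small $x$ and real $p$,
$$
\Am_S\big(F_\mu(x);C^{\mu/q}_{[1,\Lambda]}\big)(p)
=M^{4-|S|}\Am_S\big(x;C^\mu_{[1,\Lambda/q]}\big)(p/M).
$$
\end{lemma}

\begin{proof}
After rescaling all momenta by $M$, the claim is
$\Am_S(R_Cx;C')=\Am_S(x;C+C')$, with $C=\Gamma_\mu$ and $C'=C^\mu_{[1/q,\Lambda/q]}$.
Expand $C+C'$ on the right, and let $H'$ be the set of edges not carrying $C'$.
This gives
$$
\int^Gw_G\sum_{H'}\int\bigotimes_{\gamma\in\pi_0H'}A_\gamma(x;C)\prod_{e\notin H'}C'(k_e).
$$
Everything converges absolutely, by the estimate for $C+C'$ and because
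$C,C'\ge0$.

Now contract each divergent member of $\pi_0H'$. This is an equivalence from the
groupoid of pairs $(G,H')$ to the groupoid of the following data: a pair
$(G',H'')$ in which every member of $\pi_0H''$ is convergent or a corolla, and for
each of these corollas a graph with the same leg set. The inverse is insertion.
(This is the double counting of~\cite{GKT}.) By \eqref{eq:subst} the weight
factors accordingly. The homotopy sum over the graphs inserted at a corolla is the
entry of $R_Cx$ there, so we obtain the left-hand side.
\end{proof}

An interaction is {\em local} if $x_2$ is a combination of $1$ and $p^2$, the entry
$x_4$ is a constant in $\Cp$, and all other entries vanish. Local interactions form
a finite-dimensional subspace $B_+$. For these, $\Am_S(x;C)$ is the ordinary
unsubtracted Feynman series. Let $\one\in B_+$ be given by $x_2=1$, $x_4=0$.

\begin{prop}\label{prop:spec}
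The operator $L=DF_0(0)$ has spectrum in $\{0\}\cup\{q^k:k\ge-1\}$. There is an
invariant decomposition
$$
B=B_+\oplus B_-,\qquad B_+=\C\one\oplus\MM,
$$
such that $L\one=q^{-1}\one$, $L$ is the identity on $\MM$, and $L$ has spectral
radius at most $q$ on $B_-$.
\end{prop}

\begin{proof}
Let $B_n$ consist of the interactions supported on graphs with at most $n$ legs. A
linear term of $A_G$ comes from a spanning subgraph, which has at least as many
legs as $G$. So $L$ preserves $B_n$. Its norm on $B/B_n$ tends to $0$ as
$n\to\infty$, by \eqref{eq:AG}. On $B_n/B_{n-2}$ it acts on each entry by
$f\mapsto M^{4-n}f(\cdot/M)$.

If $f$ vanishes to order $k$ at $0$, Schwarz's lemma gives
$|f(p)|\le e\|f\|\,|p|^ke^{|p|}$. Hence $\|f(\cdot/M^j)\|\le A_kM^{-jk}\|f\|$ for
$j\ge1$. So on the entries vanishing to order $k$, the spectral radius is at most
$M^{4-n-k}$. On their quotient by those vanishing to order $k+1$, the operator is
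the scalar $M^{4-n-k}=q^{(n+k-4)/2}$. This quotient is zero for odd $k$, by
$O(4)$-invariance.

The spectrum of an operator lies in the union of its spectra on a closed invariant
subspace and on the quotient. This proves the first claim. The pieces with
$n+k\le4$ are represented by $B_+$. This subspace is invariant: $L$ multiplies
$\one$ by $q^{-1}$, fixes $p^2$, and fixes $\lambda\in\Cp$ up to a multiple of
$\one$ coming from the tadpole. So $L$ is diagonalisable on $B_+$, and $B_+$ is
the spectral subspace of $\{q^{-1},1\}$.
\end{proof}

Let $\pi$ be the spectral projection onto $\MM$, and let $P(x)$ be the pair
consisting of $x_4(0)$ and the coefficient of $p^2$ in $x_2$. We use
$P=(\lambda,c)$ as coordinates on $\MM$. Let $F^{(2)}$ be the quadratic part of
$F_0$, and let $Q$ be the restriction of $\pi F^{(2)}$ to $\MM$.

\begin{lemma}\label{lem:Q}
We have $Q(\lambda,c)=\tau\,(b(\lambda),b_1(\lambda))$ for some quadratic form
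$b_1$.
\end{lemma}

\begin{proof}
Let $y\in\MM$ have $y_4=\lambda$ and $y_2=t+cp^2$. The quadratic part of $F_0^N(y)$
is $\sum_{j<N}L^jF^{(2)}(y)$. Since $P(\one)=0$, its image under $P$ is
$N\cdot PQ(y)+O(1)$ as $N\to\infty$.

By Lemma~\ref{lem:semi}, we can also compute this image from the two-vertex graphs
with vertices $y$ and propagator $C=C^0_{[1,\Lambda]}$, where $\Lambda=q^{-N}$. Since
$L^Ny=y$, the bivalent vertex and the tadpole add up to $\varkappa=t/\Lambda+cp^2$.

With four legs, the leg corrections are multiples of $C(0)\varkappa(0)=O(1)$. Each
bubble has the factor
$$
\frac12\int C(k)^2\frac{d^4k}{(2\pi)^4}
=\frac1{32\pi^2}\int_1^\Lambda\!\!\int_1^\Lambda\frac{d\alpha\,d\alpha'}{(\alpha+\alpha')^2}
=\frac{N\tau}{32\pi^2}+O(1).
$$
With two legs, the chain $\varkappa^2C$ has bounded coefficient of $p^2$. The
tadpole with $\varkappa$ inserted does not depend on $p$. The only other graph is
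the sunset, which depends on $\lambda$ alone.
\end{proof}

\section{The fixpoint equation}\label{sec:fix}

The eigenvalue $q^{-1}$ would create a singularity at $\zeta=-1$. We avoid it by
treating all masses at once, so that the unknown is a surface of interactions.

\begin{blanko}{The action on surfaces.}
Consider $F(\mu,x)=(\mu/q,F_\mu(x))$ on $\C\oplus B=U\oplus B_0$, where
$U=\C\oplus\C\one$ and $B_0=\MM\oplus B_-$. Its linear part is $q^{-1}$ on $U$ and
$L$ on $B_0$. Write $(n_U,n_0)$ for its nonlinear part.

Choose an equivalent norm in which the linear part has norm $q^{-1}$. On a small
ball in $U$, consider the holomorphic maps $\iota(u)=u+O(|u|^2)$, with distance
$\sup\|\iota-\iota'\|/|u|^2$. Near the inclusion, $\iota\mapsto F(\iota(q\,\cdot))$
is a contraction with constant close to $q$. The image of its fixpoint is an
invariant surface (Poincar\'e's construction). This surface is the graph of a map
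$h_0(u)=O(|u|^2)$ with values in $B_0$. Since $F_\mu(0)=0$, we have $h_0(\mu,0)=0$.

Fix $q_1\in(q,1)$ and a ball $\mathbb D\subset U$ of small radius $r$. Let
$\mathscr B$ be the Banach space of bounded holomorphic maps $\mathbb D\to B_0$. For
$\|h\|<r$ and $u\in\mathbb D$, the equation
$$
\psi=q\big(u-n_U(\psi,h(\psi))\big)
$$
has a unique solution with $|\psi|\le q_1r$, by contraction. The solution
$\psi(h,u)$ is holomorphic in both variables. Put
$\TT(h)(u)=Lh(\psi)+n_0(\psi,h(\psi))$, so that
\begin{equation}\label{eq:graph}
F(\psi,h(\psi))=(u,\TT(h)(u)).
\end{equation}
Then $\TT$ is holomorphic near $h_0\in\mathscr B$, and $\TT(h_0)=h_0$.
\end{blanko}

\begin{lemma}\label{lem:T}
The spectrum of $D\TT(h_0)$ lies in $\{0\}\cup\{q^k:k\ge0\}$. Evaluation at $u=0$
identifies the spectral subspace of $1$ with $\MM$. On it $D\TT(h_0)$ is the
identity, and the projected quadratic part of $\TT$ is $Q$.
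\end{lemma}

\begin{proof}
The derivative has the form $k\mapsto A(u)\,k(\psi(h_0,u))$. Here $A$ is bounded and
holomorphic, $A(0)=L|_{B_0}$, and $\psi(h_0,u)=qu+O(|u|^2)$. By Schwarz's lemma,
its norm on the maps vanishing to order $j$ at $0$ is $O(q_1^j)$. On their quotient
by the maps vanishing to order $j+1$, it acts as $q^jL|_{B_0}$. This gives the
spectrum, and the value $1$ arises only for $j=0$.

For $h=h_0+k$ we have $\psi(h,0)=O(\|k\|^2)$, hence $h(\psi)=k(0)+O(\|k\|^3)$. So
$\TT(h)(0)$ agrees to second order with the $B_0$-component of $F_0(k(0))$.
\end{proof}

\begin{theorem}\label{thm:Y}
There are $\rho\in\C$ and a series $Y=h_0+\sum_{n\ge1}y_nz^{-n}$ with coefficients
in $\mathscr B$ such that
$$
Y=\TT(Y\circ\sigma),\qquad\sigma(z)=z-\tau+\rho/z,
$$
and $y_1(0)=-(\lambda_*,b_1(\lambda_*))\in\MM$. This series is
$\Omega_\tau$-resurgent and summable, where $\Omega_\tau=\N+\frac{2\pi i}\tau\Z$.
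\end{theorem}

\begin{proof}
Use the identification of Lemma~\ref{lem:T}, write $\pi$ again for the spectral
projection, and take $y_1\in\MM$ as stated. Then the equation holds at order
$z^{-1}$. The component $1-\pi$ at order $z^{-n}$ determines $(1-\pi)y_n$ from the
earlier coefficients, and does not involve $\rho$ if $n=2$.

The component $\pi$ at order $z^{-2}$ reads $\tau y_1+Q(y_1)=0$, which holds by
Lemma~\ref{lem:Q}. At order $z^{-n-1}$, for $n\ge2$, it reads
$$
\tau(n-J)\,\pi y_n-\delta_{n,2}\,\rho\,y_1=\text{known terms},
$$
where $J(\lambda,c)=(Db(\lambda_*)\lambda,Db_1(\lambda_*)\lambda)$. We have
$Jy_1=2y_1$, and by \ref{theory}(1) the map $J$ has no eigenvalue in $\{2,3,\dots\}$
on $\MM/\C y_1$. So we can solve for $\rho$ and $\pi y_2$, and then for every
$\pi y_n$.

By Lemma~\ref{lem:T}, the resolvent $(1-e^{\tau\zeta}D\TT(h_0))^{-1}$ exists off
$\Omega_\tau$ and has a simple pole at $0$. Apply Theorem~\ref{thm:fix} to $Y-h_0$.
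\end{proof}

\section{Massive Green functions}\label{sec:massive}

\begin{blanko}{Fixing the mass.}\label{mass}
Let $m>0$ be small, and write $\Am_S(x)=\Am_S(x;C^{m^2}_{[1,\infty]})$. Define
$\nu(x)$ by \eqref{eq:norm}, with $\Am(x)$ in place of $\GG^\varepsilon$ and with
$C=1/\Delta$. The map $\nu$ is holomorphic near $x=0$. Its derivative at $0$ involves
only the linear part of $\Am$, so it is bounded uniformly in $m$. We have
$D\nu_0(\one)=1$, and $D\nu_4(x)=x_4$ for local $x$.

Put $x(h,s)=s\one+h(m^2,s)$. At $(h_0,0)$ this vanishes, and
$\partial_sx=\one+O(m^2)$. So for small $m$ the equation $\nu_0(x(h,s))=0$ defines a
holomorphic function $s(h)$ near $h_0$. Put
$$
X=x(Y,s(Y)),\qquad Z=(1-\nu_2(X))^{-1},\qquad\lambda=Z^2\nu_4(X).
$$
The coefficient of $1/z$ in $X$ is $y_1(0)$, plus a bounded multiple of $\one$, plus
$O(m^2)$. Therefore
\begin{equation}\label{eq:a}
a=-\ell(\lambda)=c_m/z+O(z^{-2}),\qquad c_m=1+O(m^2).
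\end{equation}
\end{blanko}

\begin{prop}\label{prop:id}
For small $m$ and every $S$, with $n=|S|$,
$$
\Am_S(X)+\delta_{n,2}\Delta=Z^{n/2}\big(\GG_S(p;\lambda)+\delta_{n,2}\Delta\big).
$$
\end{prop}

\begin{proof}
We first follow $X$ towards short distances. Put $Y_j=Y\circ\sigma^j$ and
$\mu_j=q^jm^2$, and define
\begin{equation}\label{eq:orbit}
u_0=(m^2,s(Y)),\qquad u_{j+1}=\psi(Y_{j+1},u_j),\qquad(\mu_j,X_j)=(u_j,Y_j(u_j)).
\end{equation}
Then $X_0=X$, the series $X_j$ have no constant term, and
$X_j=F_{\mu_{j+1}}(X_{j+1})$ by \eqref{eq:graph}. Each coefficient of $Y_j$ is a
polynomial in $j$, and $\psi(h_0,\cdot)$ is a contraction near $0$. By induction on
the order, each coefficient of $u_j$, and so of $X_j$, is bounded by a polynomial
in $j$.

Next we approximate this orbit by orbits that start from local interactions. Let
$P_\pm$ be the projections onto $B_\pm$, and fix $\theta\in(q,1)$. The problem
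$$
d_j=Ld_{j+1}+f_j\quad(0\le j<N),\qquad P_+d_0=0,\qquad P_-d_N=f_*
$$
has the unique solution
$$
d_j=L^{N-j}f_*+\sum_{j\le i<N}L^{i-j}P_-f_i-\sum_{i<j}L^{i-j}P_+f_i .
$$
By Proposition~\ref{prop:spec}, the solution operator is bounded uniformly in $N$
for the norm $\max_j\theta^{j-N}\|d_j\|$. For small $m$ this remains true when $L$
is replaced by $DF_{\mu_{j+1}}(0)=L+O(m^2)$.

We now solve, order by order in $1/z$, for $x_j=X_j+d_j$ with
$$
x_j=F_{\mu_{j+1}}(x_{j+1}),\qquad P_+d_0=0,\qquad P_-x_N=0 .
$$
At each order this is the linear problem above. The datum $f_*$ is a coefficient
of $-P_-X_N$. The source $f_j$ is a polynomial in lower coefficients of $X_{j+1}$ and
$d_{j+1}$, with a factor from $d_{j+1}$ in every term. By induction, each
coefficient of $d_j$ is at most $\theta^{N-j}$ times a polynomial in $N$. Hence
$x_0\to X$ coefficientwise as $N\to\infty$.

Since $x_N$ is local, $N$ applications of Lemma~\ref{lem:semi} show that
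$\Am_S(x_0)$ is the unsubtracted series with local vertices and cutoff
$\varepsilon=q^N$. By \ref{counter}(a) it equals $\GG^\varepsilon_S(\nu^\varepsilon)$,
for a series $\nu^\varepsilon$ in $1/z$ that has no constant term and does not depend
on $S$. By \ref{counter}(b), $\nu^\varepsilon\to\nu(X)$. By \ref{counter}(c) we
conclude that $\Am_S(X)=\GG^0_S(\nu(X))$. As $\nu_0(X)=0$, the claim is
\eqref{eq:Z}.
\end{proof}

\begin{blanko}{Proof of Theorem~\ref{thm:massive}.}
Fix $\tau$ and a small $m$. By Proposition~\ref{prop:id}, both $a$ and
$\chi\GG_S(p;\lambda)$ are holomorphic functions of $Y$. By Theorem~\ref{thm:Y} and
Lemma~\ref{lem:closed}, they are $\Omega_\tau$-resurgent and summable in $z$. By
\eqref{eq:a} and Lemma~\ref{lem:closed}, the same holds for $\chi\GG_S(p)$ as a
series in $a/c_m$.

Thus the Borel transform of $\chi\GG_S(p)\in\C[[a]]$ continues along all paths
avoiding $c_m\Omega_\tau$. It grows at most exponentially in closed subsectors of
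$\{\operatorname{Re}(\zeta/c_m)<0\}$. This holds for all real $p$, so by homogeneity
it holds for the Green functions of any mass.

Now fix one such Green function; $\tau$ and $m$ have become auxiliary parameters.
Given a path avoiding $\N$, choose $\tau$ so small that the path avoids
$\Omega_\tau$, and then $m$ so small that it avoids $c_m\Omega_\tau$. Likewise, any
closed subsector of the left half-plane is covered for small $m$.
\hspace*{\fill}$\Box$
\end{blanko}

\section{Massless Green functions}\label{sec:massless}

Seen from large distances, the test function $f$ is one more vertex. We follow
this vertex under the renormalisation map.

\begin{blanko}{Marked graphs.}
Fix $S$. A {\em marked graph} has one extra vertex $*$, with half-edges labelled by
$S$ and with $E(*)=\C$. Extend $\Ne$ to marked graphs with legs, by the value $1$ on
the marked corolla and by \eqref{eq:N} on all others. Lemma~\ref{lem:nest} still
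holds, up to the factor $(1-\delta)^{-|S|}$. Let $B^*$ be the space of families
$\xi=(\xi_G)$ indexed by marked graphs with legs, normed like $B$. Put $\xi_G=0$ if
$G$ has no legs.

For marked $G$, define $A_G(x,\xi;C)$ as before, using $\xi$ on the marked
component. For an unmarked $G$ with leg set $S$, let $G^*$ be obtained by joining
its legs to $*$. Put
\begin{align*}
\VV(x;C)\,\xi&=\int^Gw_GA_{G^*}(x,\xi;C)\ \in E(S),\\
(\mathsf A_\mu(x)\,\xi)_G(p)&=M^{-n(G)}A_G(x,\xi;\Gamma_\mu)(p/M).
\end{align*}
By the estimates of Section~\ref{sec:rg}, these are bounded linear maps on $B^*$
that depend holomorphically on $x$ and $\mu$. In the proof of
Proposition~\ref{prop:spec}, the scalars $M^{4-n-k}$ become $M^{-n-k}$ with $n\ge2$.
So $\mathsf A_0(0)$ has spectrum in $\{0\}\cup\{q^k:k\ge1\}$.

For $0<\mu<1$, the proof of Lemma~\ref{lem:semi} gives
\begin{equation}\label{eq:V}
\VV(x;C^\mu_{[1,\infty]})=\VV(x;\Gamma_\mu)
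+\VV\big(F_\mu(x);C^{\mu/q}_{[1,\infty]}\big)\circ\mathsf A_\mu(x).
\end{equation}
The first term comes from the case where $H'$ contains every edge. In the other
cases, only the unmarked divergent components are contracted.
\end{blanko}

\begin{blanko}{Proof of Theorem~\ref{thm:massless}.}
With the orbit \eqref{eq:orbit}, put $\Theta_j=\VV(X_j;C^{\mu_j}_{[1,\infty]})$.
Averaging $f$ over $O(4)$ does not change $\Sw_S(f)$ and puts $f$ in
$\mathscr O(S)$. Let $\xi^f\in B^*$ have entry $f$ on the marked corolla and $0$
elsewhere. Then
$$
\Theta_j\xi^f=\int f(p)\,\Am_S(X_j;C^{\mu_j}_{[1,\infty]})(p)\prod_sC^{\mu_j}_{[1,\infty]}(p_s)\,dp .
$$
By Lemma~\ref{lem:semi}, Proposition~\ref{prop:id} and homogeneity, this is
$Z^{n/2}\Sw_S(f)$ at squared mass $\mu_j$ and coupling $\lambda$, minus the free
term when $n=2$. The free term converges as $\mu_j\to0$. The constants that
normalise $\varrho$ and $\tilde a$ also converge, to finite non-zero limits. For
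$\tilde a$ this holds because $C^0_{[1,\infty]}$ is bounded and decays quadratically
in position space.

By \eqref{eq:orbit} and \eqref{eq:V}, the pairs $\vartheta_j=(u_j,\Theta_j)$ obey a
recursion
$$
\vartheta_{j+1}=\Psi(Y_{j+1},\vartheta_j),
$$
with $\Psi$ holomorphic, affine in $\Theta$, and independent of $m$. The map
$\Psi(h_0,\cdot)$ fixes
$$
\vartheta^0=\big(0,\ \VV(0;\Gamma_0)(1-\mathsf A_0(0))^{-1}\big).
$$
Its derivative $L'$ there is triangular. The diagonal blocks are $q$ and
composition with $\mathsf A_0(0)$, so the spectrum of $L'$ lies in
$\{0\}\cup\{q^k:k\ge1\}$. As $1-L'$ is invertible, the equation
$$
\vartheta=\Psi(Y,\vartheta\circ\sigma^{-1})
$$
has a unique formal solution with constant term $\vartheta^0$. By
Theorem~\ref{thm:fix} with $t=-\tau$, this solution is
$(\Z+\frac{2\pi i}\tau\Z)$-resurgent.

The sequences $\vartheta_j$ and $\vartheta\circ\sigma^j$ obey the same recursion. We
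claim that each coefficient of their difference decays exponentially in $j$. For
the constant term, this holds because $\mu_j$ decays exponentially and
$\mathsf A_0(0)$ has spectral radius less than $1$. Each higher coefficient obeys a
linear recursion whose operator tends to $L'$. Its source is bounded by a
polynomial in $j$ times lower coefficients of the difference. The claim follows by
induction on the order.

The coefficients of $\sigma^{-j}$ are polynomials in $j$, so
$\vartheta_j\circ\sigma^{-j}\to\vartheta$ coefficientwise. These estimates are
uniform for $m^2$ in an interval $[qm_1^2,m_1^2]$, and every small squared mass is
$q^jm^2$ for such an $m$.

Apply this to $S$, and to sets with two and four elements. The factor $Z$ cancels in
$\tilde a$ and in $\varrho^{-n/2}\chi\Sw_S(f)$. The expansion of the second series in
powers of the first is unchanged by the substitution $z\mapsto\sigma^{-j}(z)$.
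Hence this expansion converges as the mass tends to $0$.

The limit is obtained by eliminating $z$ between two holomorphic functions of the
series $\vartheta$. The limit of $\tilde a$ has leading term $c_m/z$. It does not
depend on $m$, so this term is $1/z$ by \eqref{eq:a}. By Lemma~\ref{lem:closed},
the limiting expansion is $(\Z+\frac{2\pi i}\tau\Z)$-resurgent. It does not depend
on $\tau$, and letting $\tau\to0$ shows that it is $\Z$-resurgent.
\hspace*{\fill}$\Box$
\end{blanko}

\end{document}
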